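\documentclass[12pt]{article}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Ran}{\operatorname{Ran}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\TF}{\mathsf{TF}}
\newcommand{\Scott}{\mathsf{Scott}}
\newcommand{\far}{\mathrm{far}}
\newcommand{\E}{\mathsf{E}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\Av}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\sn}{\mathsf{n}}
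\newcommand{\sm}{\mathsf{m}}
\newcommand{\sk}{\mathsf{k}}
\newcommand{\sh}{\mathsf{h}}
\newcommand{\sg}{\mathsf{g}}
\newcommand{\sfs}{\mathsf{s}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Sharp asymptotics of the ground state energy with self-generated magnetic field, up to the critical relativistic coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider heavy atoms and molecules with the relativistic Pauli kinetic energy and a self-generated magnetic field. We prove that if the magnetic coupling $\alpha Z$ is below a fixed constant, then the ground state energy equals the Thomas-Fermi energy plus the \emph{non-magnetic} Scott term, with the remainder $O(Z^{5/3}+Z^{3/2}d^{-1/2})$ known for the problem without field. Here $d$ is the minimal distance between nuclei. The estimate is uniform in the relativistic coupling $0\le\beta Z\le 2/\pi$, the critical value included. In particular, the magnetic Scott function is constant for small magnetic coupling, which disproves a conjecture of Erd\H{o}s, Fournais and Solovej.
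\end{abstract}

\section{Introduction}\label{s1}

Consider $N$ electrons and $M$ nuclei with charges $Z_m$ at the points $y_m$. In atomic units the Hamiltonian is
\begin{equation}
\mathsf H_{N,A}=\sum_{1\le j\le N}\Bigl(\tau_\beta(D_A)-\sum_{1\le m\le M}\frac{Z_m}{|x-y_m|}\Bigr)_{x_j}+\sum_{1\le j<k\le N}\frac1{|x_j-x_k|}
\end{equation}
on $\bigwedge^N L^2(\mathbb R^3,\mathbb C^2)$, where $p=-i\nabla$ and
\begin{equation}
D_A=\sigma\cdot(p-A),\qquad \tau_\beta(s)=(\beta^{-2}s^2+\beta^{-4})^{\frac12}-\beta^{-2},\qquad \tau_0(s)=\tfrac12s^2 .
\end{equation}
The magnetic field is self-generated, so the ground state energy is
\begin{equation}
\E_N^*=\inf_A\E_N(A),\qquad \E_N(A)=\inf\operatorname{Spec}(\mathsf H_{N,A})+\frac1\alpha\int|\nabla\times A|^2\,dx .
\end{equation}
The infimum is over real $A\in L^6$ with $\partial A\in L^2$ and $\nabla\cdot A=0$; for these $\|\nabla\times A\|=\|\partial A\|$. Put $Z=\max_mZ_m$ and $d=\min_{m\ne m'}|y_m-y_{m'}|$, with $d=\infty$ if $M=1$. We fix $M$, let $Z$ be large, and assume that
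\begin{gather}
N\asymp Z_1\asymp\dots\asymp Z_M,\qquad d\ge CZ^{-1},\label{as1}\\
0\le\beta Z\le 2\pi^{-1},\qquad 0<\alpha Z\le\kappa^*.\label{as2}
\end{gather}
The constant $\kappa^*>0$ will depend only on $M$ and on the constants in \eqref{as1}.

\begin{remark}
The bound on $\beta Z$ is necessary for semiboundedness even if $A=0$ \cite{He}. Some bound on $\alpha Z$ is necessary too: by scaling a zero mode of $D_A$ one gets $\E_N^*=-\infty$ for large $\alpha Z$ \cite{FLL,LY}.
\end{remark}

Without magnetic field
\begin{equation}\label{nonmag}
\E_N(0)=\mathcal E_N^\TF+\Scott+O(\cR),\quad \Scott=2\sum_mZ_m^2S(\beta Z_m),\quad \cR=Z^{\frac53}+Z^{\frac32}d^{-\frac12},
\end{equation}
where $\mathcal E_N^\TF$ is the Thomas-Fermi energy. The relativistic Scott function $S$ was found in \cite{SSS,FSW}, and this remainder estimate is due to Ivrii \cite{Ivr2}.

With the field and $\beta=0$, Erd\H{o}s, Fournais and Solovej \cite{EFS1} obtained a Scott term with the remainder $o(Z^2)$; see also Chapter 27 of \cite{Ivr1}. Its coefficient is a function of $\alpha Z_m$. They conjectured that this function is strictly decreasing, but could not exclude that it is constant; the question is recorded as open in \cite{FMS}. The relativistic problem with $\alpha\asymp\beta^2$, so that $\alpha Z\to0$, was treated in \cite{EFS2} for subcritical $\beta Z$ and by Bley and Fournais \cite{BF2} up to the critical value.

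The closest result is Theorem 4.1 of Ivrii \cite{Ivr3}. It assumes $\beta Z\le2\pi^{-1}-\epsilon$ and $\kappa:=\alpha Z\le\kappa^*(2\pi^{-1}-\beta Z)^{3/2}$, also with an unspecified $\kappa^*$. Its Scott term involves a function $S(\alpha Z_m,\beta Z_m)$ of two variables, and for $d\ge Z^{-1/3}$ its remainder is
\begin{equation}
O\bigl(\kappa|\log\kappa|^{\frac13}Z^{\frac{16}9}+Z^{\frac53}+\kappa Zd^{-3}\bigr).
\end{equation}
For fixed $\kappa$ that theorem gives $O(Z^{16/9})$ for atoms and, in its more detailed form, $O(Z^2/\log Z)$ for molecules with $d\asymp Z^{-1/3}$.

We prove that under \eqref{as1}--\eqref{as2}
\begin{equation}\label{result}
\E_N^*=\mathcal E_N^\TF+\Scott+O(\cR)
\end{equation}
with the same $\Scott$ and $\cR$ as in \eqref{nonmag} (Theorem~\ref{main}). Thus all magnetic terms disappear from the remainder, the critical coupling is allowed, and the Scott function does not depend on small $\kappa$ (Corollary~\ref{const}).

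The proof does not use minimizers. We write $\min(\lambda,0)$ as a smooth function plus a superposition of non-negative bumps of width $\omega$. It then suffices to estimate \emph{from below} the number of states of the magnetic operator within $\omega$ of the Fermi level, and this can be done locally. Where the field is strong, the lower bound $0$ is enough. Where it is weak, we cut it off and move the observable out of its support along the classical flow. Near a nucleus this is possible because all Kepler orbits of zero energy escape to infinity.

Several tools are borrowed. Multiscale partitions are used as in \cite{Ivr1}, and the local choice of gauge as in \cite{ES}. The resolvent estimates follow the method of \cite{CT}. Proposition~\ref{cluster} is a version of the usual quasimode bound (cf. \cite{KTZ}), proved with the multiplier of \cite{Mo}. Proposition~\ref{virial} is a zero-energy virial estimate in the spirit of \cite{FoS}. The quoted results are stated in the Appendix.

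\section{Local semiclassical trace estimates}\label{s2}

\subsection{Set-up}

We scale $x\mapsto Zx$, $A\mapsto Z^{-1}A$ and divide energies by $Z^2$. The field energy becomes $(\alpha Z)^{-1}\|\partial A\|^2$, and the one-particle operators take the form
\[
H_A=T_A-V,\qquad T_A=\tau(D_A),\qquad \tau=\tau_\gamma,\qquad \gamma=\beta Z\in[0,2\pi^{-1}].
\]
These units are used in Sections~\ref{s2} and~\ref{s3}. Let $\ell(x)=\min_m|x-y_m|$, and let $\partial^j$ denote any derivative of order $j$. We call a real potential $V$ \emph{singular} if, for some $R\ge C_0^{-1}$ and $z_m\in[C_0^{-1},1]$, the nuclei are at least $R$ apart and for $j\le3$
\begin{equation}\label{sing}
|\partial^jV|\le C_0\ell^{-1-j},\qquad |\partial^j(V-z_m|x-y_m|^{-1})|\le C_0R^{-1}\ell^{-j}\quad\text{if }|x-y_m|\le R/2 .
\end{equation}
We call $V$ \emph{bounded} if $|\partial^jV|\le C_0\la\ell\ra^{-1-j}$ for $j\le3$; in this case we put $R=1$. Constants depend only on $M$ and $C_0$.

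Vector potentials satisfy $A\in L^6$, $\partial A\in L^2$, with no gauge condition. We call $A$ \emph{small} if $\|A\|_{L^6}\le\epsilon_1$. For singular $V$ we consider only small $A$, until the last step of Section~\ref{s3}. We also allow a constant vector to be added to $A$, since this only conjugates $H_A$ by a phase.

We write $\|\cdot\|$ for the $L^2$ and operator norms, $\|\cdot\|_q$ for the Schatten (quasi)norms, and $X^-=\min(X,0)$. The center of the balls $B(\rho)$ under discussion is taken as the origin. \emph{Negligible} means $O(\omega^n)$ for every $n$, where $0<\omega\le1$ is a parameter. Time reversal $u\mapsto\sigma_2\bar u$ transforms $H_A$ into $H_{-A}$, so for real functions $\chi(x)$ and $f$
\begin{equation}\label{even}
\Tr\chi f(H_A)=\Tr\chi f(H_{-A}).
\end{equation}

\subsection{Functional analytic arguments}

\subsubsection{Kinetic energy}

Let $\Av$ be the average over $t\in[-1,1]$ with density $\frac2\pi\sqrt{1-t^2}$. Put
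\[
\varepsilon=\gamma t,\qquad J_A=(1+i\varepsilon D_A)^{-1},\qquad F_A=D_AJ_A,\qquad a=\sigma\cdot A .
\]
Passing to the adjoint of $J_A$ or $F_A$ amounts to $t\mapsto-t$. Since $\Av(1+\varepsilon^2s^2)^{-1}=2(1+\la\gamma s\ra)^{-1}$, we have
\begin{equation}\label{rep}
T_A=\tfrac12\Av\,D_AF_A=\tfrac12\Av\,F_A^*F_A .
\end{equation}
For a real Lipschitz function $\zeta$ and $\Gamma=D_A\zeta-\zeta D_{A'}$ the resolvent identity gives
\begin{equation}\label{comm}
\begin{gathered}
J_A\zeta-\zeta J_{A'}=-i\varepsilon J_A\Gamma J_{A'},\qquad F_A\zeta-\zeta F_{A'}=J_A\Gamma J_{A'},\\
T_A\zeta-\zeta T_{A'}=\tfrac12\Av\,(F_A\Gamma+J_A\Gamma F_{A'}).
\end{gathered}
\end{equation}
These are identities of forms on $H^1$, which is a form core of all our operators. Taking $\zeta=1$ we get
\begin{equation}\label{P}
P:=T_A-T_0=P_1+P_2,\quad P_1=-\tfrac12\Av\,(F_0a+J_0aF_0),\quad P_2=\tfrac12\Av\,J_0aJ_AaJ_0 .
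\end{equation}

A \emph{weight} is a function $w>0$ with $|\nabla\log w|\le\frac14$. Since $wD_Aw^{-1}=D_A+i\sigma\cdot\nabla\log w$, we have $\|wJ_Aw^{-1}\|\le2$ for every $A$. By \eqref{comm} with $A'=A$, $[[T_A,\zeta],\zeta]=\Av\,J_A\Gamma J_A\Gamma J_A$. This gives the localization estimate
\begin{equation}\label{ims}
\bigl|\la\zeta u,T_A\zeta u\ra-\Re\la\zeta^2u,T_Au\ra\bigr|\le C\|wu\|^2\qquad\text{if }|\nabla\zeta|\le w,
\end{equation}
with an absolute constant $C$.

The kernel of $J_0$ is bounded by $C|\varepsilon|^{-1}|x|^{-2}e^{-|x|/(2|\varepsilon|)}$. So, with any weight and uniformly in $\varepsilon$, the operator $J_0$ is bounded in every $L^q$, and $\varepsilon J_0$ is bounded from $L^{3/2}$ to $L^2$ and from $L^2$ to $L^3$. For small $A$ the Neumann series then shows that $J_A$ is bounded in weighted $L^3$ and that $\|\varepsilon aJ_A\|\le C\|A\|_{L^6}$.

Put $\Lambda_A=H_A+C_1$ with a large constant $C_1$, and $\Lambda=\Lambda_0$.

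\begin{proposition}\label{form}
\textup{(i)} $\Lambda\ge c\la p\ra^{2/3}$. If $\gamma\le\frac1{10}$, then $\Lambda\ge c(T_0+1)$.

\textup{(ii)} Let $A$ be small and let $w_1,w_2$ be weights not exceeding $1$ on $\supp A$. Then for $|s|\le1$ and $j=1,2,3$
\begin{equation}\label{formb}
\|\Lambda^{-\frac12}w_1(\partial_s^jT_{sA})w_2\Lambda^{-\frac12}\|\le C\|A\|_{L^6}^j .
\end{equation}
In particular, the forms of $\Lambda_A$ and $\Lambda$ are comparable.
\end{proposition}

\begin{proof}
(i) By \eqref{ims} it suffices to consider one nucleus. As $\tau_\gamma$ decreases in $\gamma$, we have $T_0\ge\frac\pi2|p|-C$, and even $\frac12T_0\ge\frac\pi2|p|-C$ if $\gamma\le\frac1{10}$. Apply Theorem~\ref{A1}(i).

(ii) Let $(q_1,q_2)=(2,3)$ if $\gamma\le\frac1{10}$ and $(q_1,q_2)=(\frac94,\frac{18}7)$ otherwise, so that $q_1^{-1}+q_2^{-1}=\frac56$. Then
\[
\Av\|F_0u\|_{L^{q_1}}+\|u\|_{L^{q_2}}+\bigl(\Av\|J_0u\|_{L^3}^2\bigr)^{\frac12}\le C\|\Lambda^{\frac12}u\|.
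\]
In the first case this follows from \eqref{rep} and $H^{1/2}\subset L^3$. In the second it follows from Sobolev embeddings, because $F_0\colon H^{1/3}\to H^{1/6}$ and $J_0\colon H^{1/3}\to H^{1/2}$ have norms $O(|t|^{-5/6})$ and $O(|t|^{-1/6})$. By \eqref{comm} the estimate remains true for $w^{-1}F_0w$ and $w^{-1}J_0w$. Now apply H\"older's inequality in \eqref{P} and use $\partial_sJ_{sA}=i\varepsilon J_{sA}aJ_{sA}$.
\end{proof}

\subsubsection{Rough trace estimates}

For a ball $B$ of radius $\rho\ge1$ put $w_B=e^{-\dist(x,B)/100}$. Let $\Xi_A=\rho^3$ if $A$ is small, and $\Xi_A=\rho^3+\int w_B^8|\partial A|^2\,dx$ otherwise.

\begin{proposition}\label{rough}
\textup{(i)} For $n\ge1$ and $|j|,|j+n|\le25$ we have $\|w_B^{j+n}\Lambda_A^{-n}w_B^{-j}\|_{10/n}\le C\,\Xi_A^{n/10}$.

\textup{(ii)} Let $f$ be a Schwartz function, let $A$ be small, let $|\chi|\le1$, and let $A$ and $\chi$ be supported in $B$. Then $|\partial_s^j\Tr\chi f(H_{sA}/\omega)|\le C\rho^3\omega^{-j}\|A\|_{L^6}^j$ for $|s|\le1$, $j\le3$.
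\end{proposition}

\begin{proof}
(i) Write $w=w_B$. By \eqref{ims}, $\Re(w^j\Lambda_Aw^{-j})\ge\Lambda_A-C\ge\frac12\Lambda_A$. Hence the operators $X_j=\Lambda_A^{1/2}w^j\Lambda_A^{-1}w^{-j}$ are bounded. The operator in question is a product of $n$ factors $w\Lambda_A^{-1/2}X_i$, so it suffices to show that $\|w\Lambda_A^{-1/2}\|_{10}^{10}\le C\Xi_A$.

For small $A$ this follows from Proposition~\ref{form} and the Kato-Seiler-Simon inequality. Otherwise $V$ is bounded and $\Lambda_A\ge c\la D_A\ra$. With $\mathsf r=((p-A)^2+1)^{-1}$ we have $\la D_A\ra^{-2}=\mathsf r+\mathsf r\,\sigma\cdot(\nabla\times A)\la D_A\ra^{-2}$. By the diamagnetic inequality the kernel of $\mathsf r$ is bounded by $e^{-|x-y|}|x-y|^{-1}$. Hence, by the Araki-Lieb-Thirring inequality,
\[
\|w\la D_A\ra^{-\frac12}\|_8^8\le\|w^4\la D_A\ra^{-2}\|_2^2\le C\Xi_A .
\]

(ii) Write $f(H_{sA}/\omega)=\Lambda_{sA}^{-50}\tilde f(H_{sA}/\omega)$. By the Helffer-Sj\"ostrand formula and \eqref{formb}, the $j$-th derivative of the last factor has norm at most $C\omega^{-j}\|A\|_{L^6}^j$. Each term in a derivative of $\chi\Lambda_{sA}^{-50}$ of order at most $3$ contains $13$ consecutive resolvents, preceded by $\chi$ or by some $\partial_s^iT_{sA}$. We extract $w^{10}$ from this preceding factor, using \eqref{formb} in the second case. By (i), $\Lambda_{sA}^{1/2}w^{10}\Lambda_{sA}^{-11}=X_{10}w^{10}\Lambda_{sA}^{-10}$ has trace norm $O(\rho^3)$.
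\end{proof}

Statement (i) with $n=20$ turns operator bounds into trace bounds. Namely, if $\Omega\subset B$ and
\begin{equation}\label{X}
X=1_\Omega\bigl(f(H_A/\omega)-f(H_{A'}/\omega)\bigr)1_\Omega,
\end{equation}
then
\begin{equation}\label{optr}
\|X\|_1\le\|X\|_{1/2}^{1/2}\|X\|^{1/2}\le C(\Xi_A+\Xi_{A'})\|X\|^{1/2}.
\end{equation}
The next lemma will make small errors proportional to the field energy.

\begin{lemma}\label{interp}
Let $\phi\in C^3[-1,1]$ be even, with $\phi(0)=0$, $|\phi'''|\le a_3$ and $|\phi(s)|\le a_2s^2+a_0+\epsilon$, where $a_0\ge0$ and $0<\epsilon\le a_3$. Then $|\phi(s)|\le(a_2+2\epsilon^{1/3}a_3^{2/3})s^2+a_0$.
\end{lemma}

\begin{proof}
Let $s_1=(\epsilon/a_3)^{1/3}$. For $|s|\ge s_1$ use $\epsilon\le\epsilon s^2s_1^{-2}$. For $|s|\le s_1$ Taylor's formula gives $|s^{-2}\phi(s)-s_1^{-2}\phi(s_1)|\le a_3s_1$.
\end{proof}

\subsubsection{Finite speed of propagation}

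\begin{proposition}\label{agmon}
Let $V\le\sk^2$ on a spherical shell of width $l\ge\sk^{-1}$. Let $\Omega$ be one of the two components of its complement, and let $A=A'$ on $\Omega$ and on the shell. Then for $|z|\le\sk^2$ and $0<y=|\Im z|\le1$
\[
\bigl\|1_\Omega\bigl((H_A-z)^{-1}-(H_{A'}-z)^{-1}\bigr)1_\Omega\bigr\|\le C\sk^2y^{-2}e^{-cyl/\sk}.
\]
\end{proposition}

\begin{proof}
Divide the shell into five equal layers, counted from $\Omega$. Let $\phi$ be radial, vanish on $\Omega$, and vary only in the second layer, where it grows with slope $\lambda=cy/\sk\le c\min(1,\sk)$. Let $\zeta$ be supported in the shell and equal to $1$ on the three middle layers, with $|\nabla\zeta|\le C/l$. Put $\cN(u)^2=\Av\|\zeta F_Au\|^2$. By \eqref{rep}, \eqref{comm} and \eqref{ims},
\[
\cN(u)^2\le C\Re\la\zeta^2u,H_Au\ra+C\sk^2\|u\|^2 .
\]
Formula \eqref{P}, with $D_A$ in place of $D_0$ and $-i\sigma\cdot\nabla\phi$ in place of $a$, gives
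\[
|\la v,(e^\phi T_Ae^{-\phi}-T_A)u\ra|\le C\lambda\bigl(\cN(u)\|v\|+\cN(v)\|u\|\bigr)+C\lambda^2\|u\|\|v\|.
\]
Let $u=e^\phi(H_A-z)^{-1}f$ with $f$ supported in $\Omega$, so that $(e^\phi H_Ae^{-\phi}-z)u=f$. Testing with $\zeta^2u$ we get $\cN(u)\le C\sk\|u\|+C\sk^{-1}\|f\|$. Testing with $u$ and taking the imaginary part we get
\[
y\|u\|\le\|f\|+C\lambda\cN(u)+C\lambda^2\|u\|.
\]
For small $c$ it follows that $\|u\|+\sk^{-1}\cN(u)\le Cy^{-1}\|f\|$.

Therefore, for $v=(H_A-z)^{-1}f$, the norms of $v$, $J_Av$ and $\sk^{-1}F_Av$ over the fourth layer are at most $Cy^{-1}e^{-\lambda l/5}\|f\|$, in mean square with respect to $t$. The same holds with $A'$ or $\bar z$. Let $\theta$ equal $1$ on $\Omega$ and drop to $0$ in the fourth layer. The operator to be estimated equals
\[
-1_\Omega(H_A-z)^{-1}(T_A\theta-\theta T_{A'})(H_{A'}-z)^{-1}1_\Omega .
\]
Apply \eqref{comm}, where now $\Gamma=-i\sigma\cdot\nabla\theta$.
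\end{proof}

Fix $\varphi$ whose Fourier transform is an even non-negative function in $C_0^\infty(-\epsilon_0,\epsilon_0)$, normalized so that
\begin{equation}\label{g}
g=\varphi^2\qquad\text{satisfies}\qquad\int_0^\infty\bigl(g(0)-g(t)\bigr)t^{-2}\,dt=\tfrac12 .
\end{equation}

\begin{corollary}\label{speed}
Let $X$ be given by \eqref{X}.

\textup{(i)} If $f$ is a Schwartz function, $\rho\ge1$, $A=A'$ on $B(\rho)$ and $\Omega=B(\rho/2)$, then $\|X\|\le C_n\omega^{-1}(\omega\rho)^{-n}$ for all $n$.

\textup{(ii)} In the framework of Proposition~\ref{agmon} let $\sk=Ck$, $\omega^{4/9}\le k\le1$ and $l\ge k/(2\omega)$. If $f=g$ and $\epsilon_0$ is small enough, then $\|X\|$ is negligible.
\end{corollary}

\begin{proof}
(i) The set $B(\rho)\setminus B(\rho/2)$ contains a shell of width $\asymp\rho$ on which $V\le C$. Use the Helffer-Sj\"ostrand formula and Proposition~\ref{agmon} with $\sk^2=C+|z|$.

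(ii) We have $|g(z)|\le C_n\la z\ra^{-n}e^{2\epsilon_0|\Im z|}$. Use Cauchy's formula on the boundary of $\{|\Im z|<\omega\}\cup\{|z|<k^2\}$, where $|z|/\omega\ge\omega^{-1/9}$. On the horizontal rays the resolvents are bounded by $\omega^{-1}$. On the arcs the decay in Proposition~\ref{agmon} cancels $e^{2\epsilon_0y/\omega}$.
\end{proof}

\subsubsection{Spectral projectors of the non-magnetic operator}

Let $\Pi_E$ be the spectral projector of $H_0$ for $[-E,E]$. We write $\tau(\xi)=\tau(|\xi|)$. The symbols $\nabla^2\tau$ are of order $0$ uniformly in $\gamma$. Hence for smooth $\zeta$
\begin{equation}\label{Tz}
[T_0,\zeta]=-i\nabla\zeta\cdot\nabla\tau(p)+\mathsf r_\zeta,
\end{equation}
where $\mathsf r_\zeta$ is a pseudodifferential operator of order $0$. Its symbol obeys the same polynomially weighted bounds as the derivatives of $\zeta$ of order at least $2$. Note also that $|\nabla\tau|^2\le2\tau\la\gamma\xi\ra^{-1}$.

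\begin{proposition}\label{cluster}
Let $k\le C$, $k\rho\ge c$, $E\le k^2$ and $|\partial^jV|\le Ck^2\rho^{-j}$ on $B(2\rho)$ for $j\le3$. Put $\mathsf u=\|\la x/\rho\ra^{-1}\Pi_E\|\le1$. Then every normalized $u\in\Ran\Pi_E$ satisfies $\|\nabla u\|_{L^2(B(\rho))}\le Ck$ and
\[
|u|+k^{-1}|\nabla u|\le C\mathsf u\,(kE+k^2\rho^{-1}+k^5)^{\frac12}\qquad\text{on }B(\rho).
\]
\end{proposition}

\begin{proof}
We scale to $k=1$, which replaces $\gamma$ by $\gamma k$. Let $\Theta=1+T_0\ge c\la p\ra$. Let $\zeta,\zeta'$ be cut-offs of scale $\rho$ in $B(2\rho)$, with $\zeta'=1$ in a $c\rho$-vicinity of $\supp\zeta$. We have
\[
\Theta\zeta u=(1+V)\zeta u+\zeta H_0u+[T_0,\zeta]u,\qquad H_0u\in\Ran\Pi_E .
\]
By \eqref{Tz} and pseudolocality,
\[
\|[T_0,\zeta]u\|_{H^j}\le C\rho^{-1}\bigl(\|\Theta^{\frac12}\zeta'u\|_{H^j}+\mathsf u\bigr).
\]
Let $n_j(\zeta)$ be the norm of $\Theta^{1/2}\zeta\Pi_E\colon L^2\to H^j$. Then $n_{-1}(\zeta)\le C\mathsf u$, and for $-1\le j\le3$
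\[
n_{j+\frac12}(\zeta)\le C\|\Theta\zeta\Pi_E\|_{L^2\to H^j}\le Cn_j(\zeta')+C\mathsf u .
\]
By induction, $v=\zeta u$ satisfies $\|\Theta v\|_{H^3}\le C\mathsf u$. As $\frac12p^2=T_0+\frac12\gamma^2T_0^2$, it follows that
\[
\|(\tfrac12p^2-V)v\|_{H^1}\le C\mathsf u\,(E+\rho^{-1}+\gamma^2).
\]
Let $r=|x-x_1|$ with an arbitrary $x_1$, and $\mathsf Mv=\partial_rv+v/r$. Integration by parts gives $\Re\la\mathsf Mv,p^2v\ra\ge2\pi|v(x_1)|^2$ and $2\Re\la\mathsf Mv,Vv\ra=-\int\partial_rV|v|^2\,dx$. By Hardy's inequality $\|\mathsf Mv\|\le3\|\nabla v\|$. Hence
\[
\|v\|_{L^\infty}^2\le C\|(\tfrac12p^2-V)v\|\|\nabla v\|+C\rho^{-1}\|v\|^2 .
\]
Apply this to $v$ and to $\nabla v$, and scale back.
\end{proof}

Near a nucleus we need a better bound than $\mathsf u\le1$. Let $\zeta_0\in C_0^\infty(B(4))$ equal $1$ on $B(2)$.

\begin{proposition}\label{virial}
There are $\delta\in(0,\frac1{10})$ and $c_1>0$ with the following property. If $V$ is singular, $y_m=0$ and $1\le r=E^{-2/3}\le c_1R$, then
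\[
\|\la x\ra^{-\frac12-2\delta}\Pi_E\|+\|\Lambda^{\frac12}\zeta_0\Pi_E\|_2\le Cr^{-\frac12-2\delta}.
\]
\end{proposition}

\begin{proof}
Put $T^\flat=T_0\la\gamma p\ra^{-1}\ge c\min(p^2,1)$; by Proposition~\ref{form}, $T^\flat\le C\Lambda$. Let $v$ belong to the domain of $H_0$ and be supported in $B(2r)$. Put
\[
f=H_0v,\qquad I=\|\la x\ra^{-\frac12}v\|,\qquad q=\la v,T^\flat v\ra^{\frac12},\qquad F=\|\la x\ra f\|.
\]
We claim that
\begin{equation}\label{carl}
I+q\le CF .
\end{equation}
On $\supp v$ we have $V=z_m|x|^{-1}+U$ with $|U|+|x||\nabla U|\le CR^{-1}$, and $R^{-1}\|v\|^2\le Cc_1I^2$. Split $v=v_1+v_2$ with $v_1=1_{\{|p|\le1\}}v$. By Hardy's inequality $\||x|^{-1}v_1\|+\|\nabla v_1\|+\|v_2\|\le Cq$. Testing the equation with $v_1$ we estimate $z_m\la v_1,|x|^{-1}v_1\ra$ and obtain
\begin{equation}\label{v1}
I^2\le C(q^2+qF+c_1I^2).
\end{equation}

Next let $\hat x=x/\la x\ra$. Then
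\[
(1+T_0)\hat xv_2=\hat x(f+Vv-T_0v_1+v_2)+[T_0,\hat x]v_2,
\]
and $|\hat xV|\le C\la x\ra^{-1}$ on $\supp v$. By \eqref{Tz}, both $(1+T_0)^{-1}$ and $(1+T_0)^{-1}[T_0,\hat x]$ map $L^2$ to $H^1$. So $\|\hat x\cdot\nabla v\|\le C(I+q+F)$; in particular, $x\cdot\nabla v\in L^2$.

Let $v_s(x)=e^sv(e^sx)$ and $H^{(s)}=e^{-s}\tau(e^sp)-z_m|x|^{-1}-e^{-s}U(e^{-s}x)$. A change of variables gives $\la v_s,H_0v\ra=\la v,H^{(s)}v_{-s}\ra$, that is,
\[
\la v_s-v,f\ra-\la f,v_{-s}-v\ra=\la v,(H^{(s)}-H^{(0)})v_{-s}\ra .
\]
The Coulomb term cancels on the right. Divide by $s$ and let $s\to0$. Since $p\cdot\nabla\tau(p)-\tau(p)=T^\flat$, we get
\[
q^2=2\Re\la x\cdot\nabla v+v,f\ra-\int(U+x\cdot\nabla U)|v|^2\,dx\le C(I+q+F)F+Cc_1I^2 .
\]
Together with \eqref{v1} this proves \eqref{carl} for small $c_1$.

Now let $w=\la x\ra^{-2\delta}$. By \eqref{Tz}, $\|\la x\ra w[T_0,w^{-1}]v\|\le C\delta(q+I)$. So for small $\delta$ we may replace $F$ in \eqref{carl} by $\|\la x\ra wH_0w^{-1}v\|$. Take $v=w\zeta u$, where $u\in\Ran\Pi_E$ is normalized and $\zeta$ is a cut-off in $B(2r)$ equal to $1$ on $B(r)$. By \eqref{ims}, $\|T_0^{1/2}(\nabla\zeta\,u)\|\le Cr^{-3/2}$. Then by \eqref{Tz}
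\[
\|\la x\ra^{-\frac12-2\delta}\zeta u\|\le C\|\la x\ra^{1-2\delta}H_0\zeta u\|\le Cr^{1-2\delta}(E+r^{-\frac32}).
\]
This gives the first bound, which is trivial outside $B(r)$. For the second one take $w=w_{B(4)}$, write
\[
\Lambda^{\frac12}\zeta_0\Pi_E=(\Lambda^{\frac12}\zeta_0\Lambda^{-\frac12})\,X_6\,(w^6\Lambda^{-5}w^{-1})\,(w\Pi_E)\,\Lambda^6\Pi_E,
\]
and use Proposition~\ref{rough}(i) and the first bound.
\end{proof}

\subsection{Microlocal analysis and local theory}

\subsubsection{Elements}

Let $\omega\le\omega_1$ and $r_\omega=(K/\omega)^{2/3}$. We choose first a large $K$, then small constants $c_K$ and $\epsilon_2$, and finally a small $\omega_1$. An \emph{element} consists of a center $x_0$, a momentum $k$, a length $L$ and a local scale $\rho(x)$. There are three kinds.

For a \emph{central} element $V$ is singular and
\[
x_0=y_m,\quad L=r_\omega\le c_KR,\quad k=L^{-\frac12},\quad \rho=\la x\ra,\quad V_0=z_m|x|^{-1},\quad \upsilon=L/R .
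\]
In this subsection the constants $C$ may depend on $K$ only for central elements.

For the other two kinds $\ell=\ell(x_0)\ge r_\omega/4$ and
\[
k=k(x_0),\qquad k(x)=|V(x)|^{\frac12}+\omega^{-1}|\nabla V(x)|+\omega^{\frac49},\qquad \rho=L=k/\omega .
\]
Then $k\le C\ell^{-1/2}+\omega^{4/9}$ and $L\le CK^{-2/3}\ell$. The rescaled potential $v(x)=k^{-2}V(x_0+Lx)$ satisfies
\begin{equation}\label{v}
|v(0)|^{\frac12}+|\nabla v(0)|+k^{-1}\omega^{\frac49}=1,\qquad |\partial^2v|+|\partial^3v|\le CK^{-2}\quad\text{on }B(20).
\end{equation}
By Taylor's formula, $k(x)\asymp k$ on $B(20L)$. If $k\le2\omega^{4/9}$, the element is \emph{shallow} and we put $\upsilon=0$.

Otherwise the element is \emph{regular}, and then $k\le C\ell^{-1/2}$. In this case let $V_c$ be the Coulomb potential of the nearest nucleus if $\ell\le R/4$, and $V_c=0$ if not. Let $V_0$ be $V_c$ plus the Taylor polynomial of degree $2$ of $V-V_c$ at $x_0$, and put
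\[
\upsilon=L^3k^{-2}\ell^{-3}(R+\ell)^{-1}\le CK^{-2}.
\]
The rescaled $V_0$ satisfies \eqref{v}, with the same bound for all higher derivatives.

For every element put
\[
\varpi=\rho/L,\qquad k_\rho=k\varpi^{-\frac12},\qquad h=(kL)^{-1},\qquad \sn=h^{-2},\qquad w=w_{B(8L)} .
\]
Let $\hat h=1$ for shallow elements and $\hat h=h$ for the others. We have
\begin{equation}\label{par}
\omega^{\frac49}\le k\le C\omega^{\frac13},\qquad k\le\omega L\le Ck,\qquad h\le\omega^{\frac19},\qquad k_\rho^2\rho\le C .
\end{equation}
On $B(20L)\cap\{\ell\ge\frac12\}$ we have $|\partial^jV|\le Ck_\rho^2\rho^{-j}$. For non-shallow elements $U=V-V_0$ satisfies there $|U|+\rho|\nabla U|\le Ck^2\upsilon$.

For a central element we cover $B(9L)\setminus B(1)$ by dyadic \emph{zones} $|x|\asymp\rho$, and treat $\rho$ as a constant in each of them. For the other elements the only zone is $B(9L)$. Thus positive powers of $\varpi$ are summable over zones.

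From now on $E$ runs over $\omega,2\omega,4\omega,\dots$, and
\[
\pi_\omega=\Pi_\omega,\qquad\pi_E=\Pi_E-\Pi_{E/2}\ \ (E>\omega),\qquad\mu_E=\bigl(\min(E,k^2)/\omega\bigr)^{\frac12}.
\]
We regard an orthonormal system $\vec u=(u_i)$ as an $\ell^2$-valued function. All our $L^q$-bounds for linear operators extend to such functions. If $\vec u$ lies in $\Ran\Pi_E$ and $E\le1$, then in each zone
\begin{equation}\label{m}
|\vec u|+\frac{|\nabla\vec u|}{k_\rho+E^{1/2}}\le C\sm,\qquad
\sm=\begin{cases}(kE)^{\frac12}\varpi^{-\frac12+2\delta}&\text{if }E\le k_\rho^2,\\ E^{\frac34}&\text{if }E>k_\rho^2.\end{cases}
\end{equation}
Indeed, by Bessel's inequality it suffices to consider one function, and we apply Proposition~\ref{cluster} with momentum $k_\rho+E^{1/2}$. The bound $\mathsf u\le1$ is enough unless the element is central and $\rho\le r=E^{-2/3}\le L$. In that case Proposition~\ref{virial} gives $\mathsf u\le C(\rho/r)^{1/2+2\delta}$, so that $\mathsf u^2\rho^{-2}\le Ck_\rho E(r/\rho)^{1/2-4\delta}\le C\sm^2$. Likewise $\|\Lambda^{1/2}\zeta_0\Pi_E\|_2\le C\sm$, with $\sm$ taken at $\rho=1$. Consequently, for $E\le k^2$,
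\begin{equation}\label{count}
\|w\Pi_E\|_2^2+\|\varpi^{-\frac12}1_{B(8L)}\Pi_E\|_2^2\le C\sn E/\omega,\qquad\|\varpi^{-\frac12}\Pi_E\|\le C(E/\omega)^{\frac13}.
\end{equation}
The part of $w$ outside $B(9L)$ is negligible here by Proposition~\ref{rough}(i).

\subsubsection{Transport of the observable}

We call $\chi\in C_0^\infty(B(4L))$ \emph{admissible} if $0\le\chi\le1$ and $|\partial^j\chi|\le C_jL^{-j}$. For a central element we also require $\chi=1$ on $B(L/4)$. By $X^\#$ we denote either $X$ or $X^*$.

\begin{proposition}\label{transport}
An admissible $\chi$ can be written as
\begin{equation}\label{dec}
\chi=i[H_0,G]+Y+Y_\far+Y_U
\end{equation}
with the following properties.

\textup{(i)} The kernel of $G=G^*$ is scalar and supported where $x,y\in B(8L)\cap\{\ell\ge1\}$ and $|x-y|\le\rho/3$. For all $i,j,n$
\[
|\partial_x^i(\partial_x+\partial_y)^jG(x,y)|\le C_{ijn}\,\rho^{1-j}k_\rho^{2+i}\la k_\rho(x-y)\ra^{-n}.
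\]

\textup{(ii)} $\|Y_\far\|\le C$ and $\|Y_U\|\le C\upsilon$. Their kernels are supported in $(B(8L)\setminus B(3L))^2$ and $B(8L)^2$ respectively.

\textup{(iii)} $\|Y\|\le C$, and for $E\le k^2$
\[
\|Y^\#\Pi_E\|\le C\hat hE/\omega,\qquad\|Y^\#\Pi_E\|_2\le C\hat h\,\sn^{\frac12}(E/\omega)^{\frac32}.
\]
\end{proposition}

\begin{proof}
For a shallow element take $Y=\chi$, let the other terms vanish, and use \eqref{count}.

Otherwise let $\sh=\frac12\xi^2-V_0$. Let $\Psi_t$ be its Hamiltonian flow, and let a dot denote the derivative along the flow. Write $q\in S(\mathsf a)$ if $|\partial_x^i\partial_\xi^jq|\le C_{ij}\,\mathsf a\,\rho^{-i}(k_\rho+|\xi|)^{-j}$. We first find real symbols, supported in $|x|\le6L$, such that
\begin{equation}\label{symb}
\chi=\dot\sg+q_\far+\sh q_1+q_2+e .
\end{equation}
Here $\sg\in S(\rho/k_\rho)$, $q_\far\in S(1)$ and $q_1\in S(k_\rho^{-2})$ are supported in $|\xi|\le Ck_\rho$, and $q_\far=0$ for $|x|\le4L$. The symbol $q_2\in S(1)$ is supported where $\tau-V_0\ge c(k_\rho^2+\tau)$, and $e\in S(h\varpi^{-1/2})$. In the central case all these symbols except $e$ vanish for $|x|\le2$.

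We use the following device, stated in the variables $x/L$, $\xi/k$. Let $q\in S(1)$ be supported in $|x|\le4$, away from the nucleus. Suppose that the trajectory through each point of $\supp q\cap\{|\sh|\le c\}$ reaches $|x|=5$ at some time $|t|\le C$, staying away from the nucleus. Split off from $q$ finitely many pieces $q'$ with small supports, so that the rest vanishes for $|\sh|\le c/2$. For each piece write
\[
q'=q'\circ\Psi_{-t}+\Bigl(\int_{-t}^0q'\circ\Psi_s\,ds\Bigr)^{\textstyle\cdot}.
\]
This represents $q$ in the form \eqref{symb} with $e=0$.

For a regular element the device applies to $q=\chi$. Indeed, by \eqref{v} we have $|\xi|+|\nabla v(0)|\ge c'$ at the points in question. For bounded times the trajectory is $x+t\xi+\frac12t^2\nabla v(0)+O(K^{-2})$ as long as it stays in $B(20)$, so it reaches $|x|=5$.

For a central element we return to the unscaled variables and use
\[
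\mathsf t=\frac{|x|\,x\cdot\xi}{z_m}-\frac{(x\cdot\xi)^3}{3z_m^2},\qquad
\dot{\mathsf t}=1+2\sh\Bigl(\frac{|x|}{z_m}-\frac{(x\cdot\xi)^2}{z_m^2}\Bigr).
\]
The second formula follows from $(x\cdot\xi)^{\textstyle\cdot}=2\sh+z_m|x|^{-1}$. Let $\theta=\theta(|x|\xi^2)$ be a compactly supported cut-off, equal to $1$ on a long interval $[0,C]$. Since $|x|\xi^2=2|x|\sh+2z_m$, the symbol $\dot\theta$ is divisible by $\sh$. So for $\sg_1=(\chi-\zeta_0)\theta\mathsf t$ we have
\[
\chi-\dot\sg_1=\bigl(\zeta_0+\theta\mathsf t\,\xi\cdot\nabla\zeta_0\bigr)+(\chi-\zeta_0)(1-\theta)+\sh q_1-\theta\mathsf t\,\xi\cdot\nabla\chi .
\]
The first term is $e$, since $h\varpi^{-1/2}=\la x\ra^{-1/2}$. The second is of type $q_2$. The last is supported in $|x|\ge L/4$, and the device applies to it. Indeed, $x\cdot\xi$ increases on $\{\sh=0\}$, so each trajectory moves outward to infinity in one of the two time directions. This proves \eqref{symb}.

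Now we use the Weyl calculus for the metric $\rho^{-2}dx^2+k_\rho^{-2}d\xi^2$ \cite[Chapter 18]{Ho}. Its gain is $(\rho k_\rho)^{-1}=h\varpi^{-1/2}$. We have $\tau\in S(k_\rho^2+\tau)$ uniformly in $\gamma$, and we modify $V_0$ outside $B(8L)\cap\{\ell\ge1\}$ so that $V_0\in S(k_\rho^2)$. For $|\xi|\le Ck_\rho$ we have $\tau-\frac12\xi^2\in S(k_\rho^4)$, and $k_\rho^2\le Ch\varpi^{-1/2}$. So replacing $\sh$ by $\tau-V_0$ in \eqref{symb} changes only $e$.

Let $G$, $Y_\far$ and $Q$ be the quantizations of $\sg$, $q_\far$ and $q_1+q_2(\tau-V_0)^{-1}$, with their kernels cut off smoothly to $|x-y|\le\frac14\rho(\frac{x+y}2)$. The cut-off changes the symbols by terms of arbitrarily high order in the gain. We obtain (i), and also \eqref{dec} with
\[
Y=QH_0+\operatorname{Op}(e'),\qquad Y_U=i[U,G]+QU,\qquad e'\in S(h\varpi^{-\frac12}).
\]
Since $\|Q\|\le Ck^{-2}$, Schur's test gives (ii). As $[T_0-V_0,G]$ is bounded, so is $Y$.

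The symbol of $k_\rho^2Q$ has order at most $-1$ in $\xi/k_\rho$. So Schur's test also gives $\|[U,Q]\|\le C\sup k_\rho^{-3}|\nabla U|\le Ch$. Moreover, $[T_0-V_0,Q]$ has a symbol in $S(h\varpi^{-1/2})$. By pseudolocality, each of $Y$ and $Y^*$ therefore has the form
\[
Q1_{B(8L)}H_0+hY'\varpi^{-\frac12}1_{B(8L)},\qquad\|Y'\|\le C,
\]
up to an operator with negligible trace norm. Now (iii) follows from \eqref{count} and $\omega k^{-2}\le Ch$.
\end{proof}

\subsubsection{Estimates of the perturbation}

In the rest of this section $A$ is supported in $B(2L)$, and
\begin{equation}\label{eta}
b=\|\varpi^\delta\partial A\|,\qquad\eta=\hat hLb^2\le\epsilon_2,\qquad\sfs=\sn^{\frac12}L^{\frac12}b .
\end{equation}
Thus $\hat h\sfs^2=\sn\eta$ and $b^2\le k$. For each zone put $b_\rho=b\varpi^{-\delta}\le Ck_\rho^{1/2}$ and $w_\rho=e^{-\dist(x,\,\text{zone})/8}$. The Hardy and Sobolev inequalities give $\|\varpi^\delta\rho^{-1}A\|+\|\varpi^\delta A\|_{L^6}\le Cb$. Hence
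\begin{equation}\label{Aloc}
\|w_\rho\partial A\|+\rho^{\frac12-\frac3q}\|w_\rho A\|_{L^q}\le Cb_\rho\quad(2\le q\le6),\qquad\|A\|_{L^6}\le Ck^{-2\delta}b .
\end{equation}
In particular, $A$ is small. Define
\[
\cP u=\bigl(\Lambda^{-\frac12}w^{-1}Pu,\ kaJ_0u\bigr),
\]
where the second component is measured in mean square with respect to $t$.

Let $\|X\|_{(\sn)}$ be the $\ell^2$-norm of the $\lceil\sn\rceil$ largest singular values of $X$. It equals the supremum of $\|X\vec u\|$ over orthonormal systems of $\lceil\sn\rceil$ functions. Splitting $X$ after these singular values we see that
\begin{equation}\label{kyfan}
\|X'X\|_2,\ \|XX'\|_2\le\bigl(\|X'\|+\sn^{-\frac12}\|X'\|_2\bigr)\|X\|_{(\sn)} .
\end{equation}

\begin{proposition}\label{pert}
We have
\begin{equation}\label{pertb}
\|\cP\Pi_E\|_2\le C\sfs(\omega E)^{\frac12}\quad\text{for }E\le k^2,\qquad\sum_E\mu_EE^{-1}\|\cP\Pi_E\|_{(\sn)}\le C\sfs .
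\end{equation}
\end{proposition}

\begin{proof}
By Proposition~\ref{form} and its proof, $\|\cP\Lambda^{-1/2}\|\le C\|A\|_{L^6}$. So a term of the sum with $E>1$ is at most
\[
Ch^{-\frac12}\sn^{\frac12}E^{-\frac12}\|A\|_{L^6}\le C\sfs k^{\frac12-2\delta}E^{-\frac12},
\]
and these terms are summable. There are $O(|\log\omega|)$ other terms.

Let $E\le1$, and let $\vec u$ be an orthonormal system in $\Ran\Pi_E$. Split it by a partition of unity into pieces in the zones, a piece outside $B(3L)$ and, for a central element, the piece $\zeta_0\vec u$. The outer piece contributes $O(e^{-cL}b)$, by the decay of the kernels of $J_0$ and $F_0$. The inner piece contributes at most $C\|A\|_{L^6}\|\Lambda^{1/2}\zeta_0\Pi_E\|_2\le Cb_\rho\sm$ with $\rho=1$. This is covered by the right-hand side of \eqref{zone} below.

Let $\vec v$ be the piece in a zone, and put $\sk=k_\rho+E^{1/2}$. By \eqref{m}, the $L^6$-norm of $|\vec v|+\sk^{-1}|\nabla\vec v|$ is at most $C\sm\rho^{1/2}\vartheta$ with $\vartheta=1$. If the system has at most $\lceil\sn\rceil$ members, then the $L^2$-norm is $O(\sn^{1/2})$ by Proposition~\ref{cluster}, and we may take $\vartheta=\min(1,\sn\rho^{-3}\sm^{-2})^{1/6}$. By \eqref{P},
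\begin{equation}\label{Pv}
P\vec v=\tfrac12\Av\,J_0\bigl(-D_0(a\vec v)-aJ_0D_0\vec v+aJ_AaJ_0\vec v\bigr).
\end{equation}
We use \eqref{Aloc} and the weighted $L^q$-bounds for $J_0$ and $J_A$. We take $\partial A$ in $L^2$, and we take $A$ in $L^3$ in the linear terms and in $L^6$ in the quadratic one. As $b_\rho\le C\sk\rho^{1/2}$, this gives
\begin{equation}\label{zone}
\|\cP\vec v\|\le Cb_\rho\sm(1+\rho\sk\vartheta).
\end{equation}

If $E\le k_\rho^2$, then $b_\rho\sm\rho\sk\asymp\varpi^\delta\sfs(\omega E)^{1/2}$. Taking $\vartheta=1$ and summing over zones gives the first estimate. For the second one note that $\sn\rho^{-3}\sm^{-2}\le C\varpi^{-3}\omega/E$ and $(\rho\sk)^{-1}\le C(h\varpi^{-1/2})^\delta$. So the contribution of the zone to the $E$-th term is at most
\[
C\sfs\,\varpi^{\frac\delta2}\bigl(h^\delta+(\omega/E)^{\frac\delta6}\bigr).
\]
If $k_\rho^2<E\le1$, this contribution is at most
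\[
Ch^{-\frac12}b_\rho\bigl(E^{-\frac14}+\rho^{\frac12}\sn^{\frac16}\bigr)\le C\sfs\,\varpi^{\frac14-\delta}h^{\frac16}.
\]
Since $h\le\omega^{1/9}$, both bounds are summable over the zones and over $E\le1$.
\end{proof}

\begin{proposition}\label{commut}
For self-adjoint $X$ put $\|X\|_*=\sum_E\mu_E\|X\pi_E\|_2$. Then
\[
|\Tr([P,G]X)|\le Ch\sfs\|X\|_* .
\]
\end{proposition}

\begin{proof}
Split the kernel of $G$ by a partition of unity in $\frac12(x+y)$, and let $G_\rho$ be the part in one zone. Put $P^0=-\frac12(A\cdot p+p\cdot A)+\frac12|A|^2$ and $P'=P-P^0$. We claim that $X'=[P^0,G_\rho]$ and $X'=P'G_\rho$ satisfy
\begin{equation}\label{Xp}
\|X'\vec u\|\le C\rho k_\rho^{-1}b_\rho\sup_{\text{zone}}|\vec u|,\qquad\|X'\|_2\le C\rho k_\rho^{-1}b_\rho\,k_\rho^{\frac32}.
\end{equation}
We use the first bound and \eqref{m} for $E\le k^2$, and the second bound for $E>k^2$. This gives $\|X'\pi_E\|_2\le Ch\sfs\mu_E\varpi^{3/4-\delta}$. The proposition follows, because $G_\rho P'=(P'G_\rho)^*$.

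By Proposition~\ref{transport}(i), the kernel of $[P^0,G_\rho]$ at $(x,x+y)$ is bounded by $C\rho k_\rho^2\la k_\rho y\ra^{-6}f_y(x)$, where
\begin{multline*}
f_y(x)=\bigl(k_\rho+|A(x)|+|A(x+y)|\bigr)|A(x+y)-A(x)|\\+\rho^{-1}|A(x)|+|\partial A(x)|+|\partial A(x+y)| .
\end{multline*}
On the support of the kernel, $A(\cdot+y)-A$ is $O(|y|b_\rho)$ in $L^2$ and $O(b_\rho)$ in $L^6$, hence $O(|y|^{1/2}b_\rho)$ in $L^3$. As $b_\rho^2\le Ck_\rho$, the $L^2$-norm of $f_y$ there is at most $Cb_\rho\la k_\rho y\ra$. Integration in $y$ gives \eqref{Xp} for this operator.

For $P'G_\rho$ it suffices to prove that $\|P'\vec v\|\le Cb_\rho$ whenever $\vec v$ is supported in the zone and $|\partial^j\vec v|\le k_\rho^j$ for $j\le2$. Indeed, this applies to a multiple of $G_\rho\vec u$; for the second bound in \eqref{Xp} we let $\vec u$ be an orthonormal basis and use Bessel's inequality.

If all the factors $J$ in \eqref{Pv} are replaced by $1$, we get $P^0-\frac12\sigma\cdot(\nabla\times A)$, and the last term contributes $O(b_\rho)$. We remove these factors one at a time, starting from the right, using $J-1=-i\varepsilon JD$, \eqref{Aloc} and $k_\rho^2\rho\le C$. There are four errors.
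\begin{itemize}
\item The term $a(J_0-1)D_0\vec v$ has norm $O(k_\rho^2\rho b_\rho)$.
\item The term $aJ_Aa(J_0-1)\vec v$ has norm $O(\|A\|_{L^6}k_\rho\rho^{1/2}b_\rho)$.
\item In the term $\varepsilon aJ_AD_A(a\vec v)$, the function $D_A(a\vec v)$ is $O(b_\rho)$ in $L^2+L^3$. The operator $\varepsilon aJ_A$ maps this space to $L^2$.
\item The last error is $(J_0-1)(-2A\cdot p\vec v+|A|^2\vec v)+O(b_\rho)$. The gradient of the second bracket is $O(b_\rho)$ in $L^2+L^{3/2}$. The operator $\varepsilon J_0$ maps this space to $L^2$.
\end{itemize}
All four are $O(b_\rho)$.
\end{proof}

\subsubsection{Local theory}

\begin{theorem}\label{local}
Let $\chi$ be admissible, and let $A$ be supported in $B(2L)$ and satisfy \eqref{eta}. Then
\begin{equation}\label{loc}
\bigl|\Tr\chi\bigl(g(H_A/\omega)-g(H_0/\omega)\bigr)\bigr|\le C\sn(\eta+\upsilon).
\end{equation}
\end{theorem}

\begin{proof}
It suffices to prove \eqref{loc} up to a negligible error. Indeed, we can then normalize $A$ so that $\eta=\epsilon_2$, and remove the error for all $sA$, $|s|\le1$, by \eqref{even}, Proposition~\ref{rough}(ii) and Lemma~\ref{interp}.

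We may therefore multiply $\varphi(\lambda/\omega)$ by a cut-off which is supported in $|\lambda|\le k^2/4$ and equals $1$ for $|\lambda|\le k^2/8$. Let $\varphi_\pm$ and $\varphi_0$ be the resulting functions of $H_{\pm A}$ and $H_0$, and let $g_\pm$ and $g_0$ be their squares. Put
\[
\Delta_\pm=\varphi_\pm-\varphi_0,\qquad\Sigma=g_++g_--2g_0,\qquad\sn_A=\Tr w^2g_\pm,\qquad\mathsf q^2=1+\sn_A/\sn .
\]
The number $\sn_A$ is finite by Proposition~\ref{rough}, and by \eqref{even} it does not depend on the sign.

By the Helffer-Sj\"ostrand formula, $\varphi_\pm$ and $\varphi_0$ are integrals of the resolvents $R_\pm$ and $R_0$ against a measure of mass $O(\omega)$. This bound persists if the measure is multiplied by any power of $\la z/\omega\ra\omega|\Im z|^{-1}$. So under the integral sign we may use
\[
\|R_0\pi_E\|\le CE^{-1},\qquad\|\Lambda^{\frac12}R_\pm\Lambda^{\frac12}\|\le C\omega^{-1}.
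\]

\emph{Step 1.} We prove that
\begin{equation}\label{star}
\|\Delta_\pm\|_*+\|g_\pm-g_0\|_*\le C\mathsf q\,\sfs .
\end{equation}
By \eqref{ims} we have $\|\Lambda^{1/2}w\Lambda^{-1/2}\|\le C$, $\|\Lambda^{1/2}w\varphi_+\|\le C$ and $\|\Lambda^{1/2}w\varphi_+\|_2^2\le C\sn_A$. So \eqref{kyfan} gives
\[
\|\varphi_+P\Pi_E\|_2\le C\mathsf q\|\cP\Pi_E\|_{(\sn)} .
\]
Let $E\le k^2$. We have $\Delta_+(H_0-i\omega)=\tilde\Delta-\varphi_+P$, where $\tilde\Delta=(H_A-i\omega)\varphi_+-(H_0-i\omega)\varphi_0$. The resolvent identity gives $\|\tilde\Delta\pi_E\|_2\le C\omega E^{-1}\|\cP\Pi_E\|_2$. Hence
\[
\|\Delta_+\pi_E\|_2\le C\mathsf qE^{-1}\|\cP\Pi_E\|_{(\sn)}+C\omega E^{-2}\|\cP\Pi_E\|_2 .
\]
Let $E>k^2$. Then $\varphi_0\pi_E=0$. Iterating $\varphi_+H_0=H_A\varphi_+-\varphi_+P$ we get
\[
\Delta_+\pi_E=-\sum_{j\ge0}H_A^j\varphi_+P\pi_EH_0^{-j-1}.
\]
Here $|H_A|\le E/4$ and $|H_0|\ge E/2$, so the same bound holds without its last term. Summing with the help of \eqref{pertb} we get the estimate for $\Delta_+$. The proof for $\Delta_-$ and $g_\pm-g_0$ is the same.

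\emph{Step 2.} We prove that $|\Tr Y\Sigma|\le C\hat h\mathsf q^2\sfs^2$. We have
\[
\Sigma=\Delta_+^2+\Delta_-^2+(\Delta_++\Delta_-)\varphi_0+\varphi_0(\Delta_++\Delta_-).
\]
By Proposition~\ref{transport}(iii), $\|\pi_EY\pi_{E'}\|\le C\hat h\mu_E\mu_{E'}$. Hence $|\Tr Y\Delta_\pm^2|\le C\hat h\|\Delta_\pm\|_*^2$.

Let $P^\pm$ correspond to $\pm A$. The terms $P_1^\pm$ cancel in
\[
R_++R_--2R_0=\sum_\pm R_0\bigl(P^\pm R_\pm P^\pm-P_2^\pm\bigr)R_0 .
\]
We factor $\varphi_0$ into two functions $\psi$ of $H_0$ with $|\psi|=|\varphi_0|^{1/2}$, and move one of them around the trace. They decay rapidly on the scale $\omega$. So \eqref{pertb} gives $\|\cP R_0\psi\|_2\le C\sfs$, and Proposition~\ref{transport}(iii) gives $\|Y^\#\psi\|+\sn^{-1/2}\|Y^\#\psi\|_2\le C\hat h$. By \eqref{kyfan} and \eqref{pertb},
\[
\|\cP R_0Y^\#\psi\|_2\le C\hat h\sum_EE^{-1}\|\cP\Pi_E\|_{(\sn)}\le C\hat h\sfs .
\]
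The first component of $\cP$ controls $P^\pm R_\pm P^\pm$, and the second controls $P_2^\pm$. So the last two terms of $\Sigma$ contribute at most $C\omega(\omega^{-1}+k^{-2})\hat h\sfs^2\le C\hat h\sfs^2$.

\emph{Step 3.} The kernel of $G$ is smooth, and its support is compact and avoids the nuclei. Hence $\Tr([H_{\pm A},G]g_\pm)=\Tr([H_0,G]g_0)=0$, and therefore
\[
\Tr([H_0,G]\Sigma)=-\sum_\pm\Tr\bigl([P^\pm,G](g_\pm-g_0)\bigr)-\sum_\pm\Tr\bigl([P_2^\pm,G]g_0\bigr).
\]
The first sum is $O(h\mathsf q\sfs^2)$ by Proposition~\ref{commut} and \eqref{star}. By \eqref{pertb}, $\|kaJ_0\varphi_0\|_2\le C\omega\sfs$. Since $\omega G\vec u$ obeys the same pointwise bound \eqref{m} as $\vec u$, we also have $\|kaJ_0G\varphi_0\|_2\le C\sfs$. So the second sum is $O(k^{-2}\omega\sfs^2)=O(h\sfs^2)$.

\emph{Step 4.} The trace $\Tr Y_\far\Sigma$ is negligible, by \eqref{optr} and Corollary~\ref{speed}(ii) applied to the shell $2L<|x|<3L$. By \eqref{count}, $\Tr w^2g_0\le C\sn$, so $|\Tr Y_U\Sigma|\le C\upsilon(\sn+\sn_A)$. Now \eqref{even}, \eqref{dec} and $\hat h\sfs^2=\sn\eta$ give
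\begin{equation}\label{close}
|\Tr\chi(g_+-g_0)|\le C(\eta+\upsilon)(\sn+\sn_A)+\text{negligible}.
\end{equation}
Take first an admissible $\chi$ equal to $1$ on $B(3L)$. Then $\Tr(w^2-\chi)(g_+-g_0)$ is negligible, for the same reason as $\Tr Y_\far\Sigma$. So
\[
\sn_A\le C\sn+C(\eta+\upsilon)(\sn+\sn_A).
\]
We choose $K$, $c_K$ and $\epsilon_2$ so that $C(\eta+\upsilon)\le\frac12$. Then $\sn_A\le C\sn$, and \eqref{close} gives the result for every admissible $\chi$.
\end{proof}

\section{Global trace estimates in the case of Coulomb-like singularities}\label{s3}

\subsection{Removing the cut-off of the field}

Now $A$ need not have compact support. If $V$ is singular, we assume for the moment that $\|\partial A\|\le\epsilon_3$, where $\epsilon_3$ is much smaller than $\epsilon_1$. Put
\[
I(x_0)=\int\la x-x_0\ra^{-4}|\partial A|^2\,dx .
\]

\begin{proposition}\label{uncut}
\textup{(i)} For any element and any admissible $\chi$ supported in $B(L/2)$,
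\begin{equation}\label{onesided}
\Tr\chi\bigl(g(H_A/\omega)-g(H_0/\omega)\bigr)\ge-C\sn\hat hL\int_{B(2L)}\varpi^{2\delta}|\partial A|^2\,dx-C\sn\upsilon-CI(x_0).
\end{equation}

\textup{(ii)} Let $f$ be a real Schwartz function, and let $0\le\chi\le1$ be supported in $|x-x_0|\le\frac12$. Then $|\Tr\chi(f(H_A)-f(H_0))|\le CI(x_0)$.
\end{proposition}

\begin{proof}
(i) Since $g\ge0$, the left-hand side is at least $-C\sn$ by \eqref{count}. So we may assume that $\hat hL\int_{B(2L)}\varpi^{2\delta}|\partial A|^2\,dx\le c\epsilon_2$. Then $\|\partial A\|_{L^2(B(2L))}\le\epsilon_3$ for both types of $V$.

For $r=2^iL$, $i\ge0$, let $A_r=\zeta_0(2x/r)(A-\bar A_r)$, where $\bar A_r$ is the mean of $A$ over $r<|x|<2r$. By Poincar\'e's inequality $\|\partial A_r\|\le C\|\partial A\|_{L^2(B(2r))}$, and the same holds with the weight $\varpi^\delta$ for $r=L$. So Theorem~\ref{local} applies to $A_L$, and it remains to compare $A_L$ with $A$.

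On $B(r)$ the potentials $A$, $A_r$ and $A_{2r}$ differ by constants, which do not affect our traces. After these constants are removed, the operators \eqref{X} comparing them, with $f=g$ and $\Omega=B(L/2)$, have norms $O(r^{-n})$ for all $n$. This follows from Corollary~\ref{speed}(ii) if $r\le\omega^{-2}$, and from Corollary~\ref{speed}(i) otherwise. Note also that $\omega^{-1}\le r^2$.

Suppose that $\|\partial A\|_{L^2(B(4r))}\le\epsilon_3$. We normalize this quantity to $\epsilon_3$ and apply Lemma~\ref{interp}, with $a_0=a_2=0$, to
\[
\phi(s)=\Tr\chi\bigl(g(H_{sA_{2r}}/\omega)-g(H_{sA_r}/\omega)\bigr).
\]
By \eqref{optr} and Proposition~\ref{rough}(ii) we may take $\epsilon=O(r^{-n})$ and $a_3=Cr^9$. So passing from $A_r$ to $A_{2r}$ changes the trace by at most
\[
Cr^{-5}\|\partial A\|^2_{L^2(B(4r))}\le Cr^{-1}I(x_0).
\]
These changes are summable. If the supposition holds for all $r$, the traces for $A_r$ converge to the trace for $A$ by \eqref{optr}.

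Otherwise consider the first $r$ for which it fails. Then $A_r$ is still small, while $I(x_0)\ge cr^{-4}$. By \eqref{optr}, passing from $A_r$ directly to $A$ changes the trace by at most $C_nr^{-n}(L^3+L^4I(x_0))\le CI(x_0)$.

(ii) If $\|\partial A\|_{L^2(B(2))}>\epsilon_3$, both traces are $O(I(x_0))$ by Proposition~\ref{rough}(i). Otherwise the same argument with $\omega=L=1$ reduces the claim to $A_1$. For $A_1$ it follows from \eqref{even} and Proposition~\ref{rough}(ii) with $j=2$.
\end{proof}

\subsection{Trace estimates}

\begin{theorem}\label{global}
Let $V$ satisfy \eqref{sing} and let $\Tr H_0^->-\infty$. Then for all $\gamma\in[0,2\pi^{-1}]$ and all $A$, small or not,\footnote{Cf. Theorems 3.12 and 3.13 of \cite{Ivr3}.}
\begin{equation}\label{glob}
\Tr H_A^-\ge\Tr H_0^--C\|\partial A\|^2-CR^{-\frac12},
\end{equation}
where $C$ depends only on $M$ and $C_0$.
\end{theorem}

\begin{proof}
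\emph{Step 1.} We first prove \eqref{glob} in two cases: $V$ singular with $\|\partial A\|\le\epsilon_3$, and $V$ bounded with $A$ arbitrary. Define $f$ by
\begin{equation}\label{layer}
\min(\lambda,0)=f(\lambda)+\int_0^{\omega_1}g(\lambda/\omega)\,d\omega .
\end{equation}
The function $f$ and its derivatives decay rapidly at $+\infty$. By \eqref{g},
\[
f(\lambda)=\frac\lambda2-\omega_1g(0)-\lambda\int_0^{\lambda/\omega_1}\bigl(g(0)-g(t)\bigr)t^{-2}\,dt,
\]
so $f$ is smooth. As $H_A\ge-C_1$, we may treat $f$ as a Schwartz function.

Let $0\le\psi\le1$ be a smooth cut-off to a large ball containing the nuclei. Our bounds will not depend on $\psi$, and at the end we let $\psi\uparrow1$. By Proposition~\ref{uncut}(ii) and a partition of unity of unit scale,
\[
|\Tr\psi(f(H_A)-f(H_0))|\le C\|\partial A\|^2 .
\]

Fix $\omega\le\omega_1$. Let $\chi_m$ be supported in $|x-y_m|\le r_\omega/2$ and equal to $1$ for $|x-y_m|\le r_\omega/4$. Put $\chi_*=\prod_m(1-\chi_m)$.

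Consider $\psi\chi_*$. Since $k(x)\asymp k$ on $B(20L)$, we can split it into admissible functions, supported in the balls $B(L/2)$ of shallow and regular elements, so that the balls $B(2L)$ have bounded overlap. We apply \eqref{onesided} to each piece. The terms $I(x_0)$ add up to at most $C\|\partial A\|^2$. For shallow elements $\sn\hat hL=k^5\omega^{-3}\le C\omega^{-7/9}$. For regular elements $\sn\hat hL=k^3\omega^{-2}\le C\omega^{-2}\ell^{-3/2}$, and
\[
\sum\sn\upsilon\le C\omega^{-2}\int_{\ell\ge r_\omega/8}\frac{dx}{\ell^4(R+\ell)}\le\frac{Cr_\omega^2}{R+r_\omega}.
\]

Consider $\psi(1-\chi_*)$. If $r_\omega\le c_KR$, it equals $\sum_m\chi_m$, and we apply \eqref{onesided} to central elements. For them $\sn\hat hL\le C\omega^{-1}$ and $\sn\upsilon=r_\omega^2/R$. If $r_\omega>c_KR$, we use only $g(H_A/\omega)\ge0$, and lose
\[
\Tr(1-\chi_*)g(H_0/\omega)\le Cr_\omega\le\frac{Cr_\omega^2}{R+r_\omega}.
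\]
To see the first inequality, note that for $E\le r_\omega^{-1}$ Proposition~\ref{cluster} bounds the density of $\Pi_E$ on $\{1\le\ell\le r_\omega\}$ by $C(E\ell^{-1/2}+\ell^{-2})$. The integral of this is $O(r_\omega E/\omega)$. The region $\ell\le1$ and the energies above $r_\omega^{-1}$ contribute $O(1)$ by Proposition~\ref{rough}(i).

Altogether,
\[
\Tr\psi\bigl(g(H_A/\omega)-g(H_0/\omega)\bigr)\ge-C\int\mathsf w(x,\omega)|\partial A|^2\,dx-\frac{Cr_\omega^2}{R+r_\omega},
\]
where
\[
\mathsf w=\omega^{-\frac79}+\omega^{-2}\ell^{-\frac32}1_{\{\ell\ge r_\omega/8\}}+\omega^{-1}\bigl(\la\ell\ra/r_\omega\bigr)^{2\delta}1_{\{\ell\le2r_\omega\}} .
\]
Since $r_\omega\asymp\omega^{-2/3}$, we have $\int_0^{\omega_1}\mathsf w\,d\omega\le C$ uniformly in $x$, and
\[
\int_0^{\omega_1}\frac{r_\omega^2}{R+r_\omega}\,d\omega\le C\int_0^\infty\frac{r^{-1/2}\,dr}{R+r}\le CR^{-\frac12}.
\]
By \eqref{layer} this proves \eqref{glob} in the two cases.

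\emph{Step 2.} Let $V$ be singular and $\|\partial A\|>\epsilon_3$. Now errors $O(1)$ are allowed. Take a partition $\theta_0^2+\sum_m\theta_m^2=1$, with $\theta_m$ supported in $|x-y_m|\le(2C_0)^{-1}$ and $\theta_0=0$ for $\ell\le(4C_0)^{-1}$. By \eqref{ims},
\[
H_A\ge\sum_m\theta_m\bigl(T_A-|x-y_m|^{-1}-C\bigr)\theta_m+\theta_0(T_A-\tilde V)\theta_0 .
\]
Here $\tilde V=\tilde\theta V+C\sum_m\la x-y_m\ra^{-4}$, where $\tilde\theta$ is a smooth cut-off which equals $1$ on $\supp\theta_0$ and vanishes near the nuclei.

Since $T_A\ge\frac\pi2|D_A|-C$, Theorem~\ref{A1}(ii) shows that the first sum contributes at least $-C(1+\|\partial A\|^2)$ to the trace of the negative part. The potential $\tilde V$ is bounded, and $\tilde V-V\le C\sum_m\la x-y_m\ra^{-4}$. Using negative spectral subspaces of $T_0-\tilde V$ as trial spaces for $H_0$, together with Proposition~\ref{rough}(i), we get
\[
\Tr(T_0-\tilde V)^-\ge\Tr H_0^--C .
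\]
It remains to apply Step 1 to $\tilde V$.
\end{proof}

\section{Main results}\label{s4}

\subsection{Asymptotics of the ground state energy}

We return to atomic units. Let $\varrho^\TF$ and $\nu\le0$ be the Thomas-Fermi density and chemical potential, and let $\D(f,f)=\iint f(x)f(y)|x-y|^{-1}\,dxdy$. Let $\Phi\ge0$ be a smooth radial mollifier of radius $Z^{-2/3}$ with integral $1$, and put
\begin{equation}\label{W}
W=\sum_mZ_m|x-y_m|^{-1}-|x|^{-1}*\varrho^\TF*\Phi .
\end{equation}

\begin{theorem}\label{main}
There is $\kappa^*>0$, depending only on $M$ and on the constants in \eqref{as1}, such that under assumptions \eqref{as1} and \eqref{as2} the following holds, uniformly in $\alpha$ and $\beta$.\footnote{Cf. Theorem 4.1 of \cite{Ivr3}.}

\textup{(i)} With the non-magnetic Scott function $S$,
\begin{equation}
\E_N^*=\mathcal E_N^\TF+2\sum_{1\le m\le M}Z_m^2S(\beta Z_m)+O\bigl(Z^{\frac53}+Z^{\frac32}d^{-\frac12}\bigr).
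\end{equation}
In particular, the remainder is $O(Z^{5/3})$ if $d\gtrsim Z^{-1/3}$.

\textup{(ii)} Let a normalized state $\Psi$, with one-particle density $\varrho_\Psi$, and a potential $A$ have total energy at most $\E_N^*+\cR$. Then
\[
\alpha^{-1}\|\nabla\times A\|^2+\D(\varrho_\Psi*\Phi-\varrho^\TF,\,\varrho_\Psi*\Phi-\varrho^\TF)\le C\cR .
\]
\end{theorem}

\begin{proof}
The estimate from above is $\E_N^*\le\E_N(0)$ together with Theorem~\ref{A3}.

For the estimate from below we smear the electrons, as in \cite{SSS,Ivr2}. Let $\mu=\sum_j\Phi(\cdot-x_j)$. By Newton's theorem $\sum_{j<k}|x_j-x_k|^{-1}\ge\frac12\D(\mu,\mu)-CNZ^{2/3}$. We expand $\D(\mu,\mu)$ around $\varrho^\TF$ and use convexity. Denoting by $\D_\Psi$ the $\D$-term in (ii), we get
\begin{equation}\label{corr}
\la\Psi,\mathsf H_{N,A}\Psi\ra\ge\sum_j\la\Psi,(\tau_\beta(D_A)-W)_{x_j}\Psi\ra-\tfrac12\D(\varrho^\TF,\varrho^\TF)+\tfrac12\D_\Psi-CZ^{\frac53}.
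\end{equation}

Now pass to the units of Section~\ref{s2}, keeping the notation $W$ and $\nu$. By Proposition~\ref{A2}, $|\nu|\le CZ^{-2/3}$, and $W$ satisfies \eqref{sing} with $R=\min(Z^{2/3},Zd)$. Mollification preserves the bounds of that proposition: within two radii of the mollifier from a nucleus, we put the derivatives on $\Phi$.

If $\nu<0$, then $W+\nu$ does not decay, so we modify it in the classically forbidden region. Put
\[
r_0=\frac{M+1}{|\nu|},\qquad\nu'=\nu-Cr_0^{-2},\qquad\tilde\nu(x)=\nu'\,\vartheta\Bigl(r_0\sum_m|x-y_m|^{-1}\Bigr).
\]
Here $\vartheta$ is smooth, $\min(t,1)\le\vartheta(t)\le1$, $\vartheta(t)=t$ near $0$, and $\vartheta(t)=1$ for $t\ge\frac12$. Then $V=W+\tilde\nu$ satisfies \eqref{sing} with the same $R$. Moreover, $V=W+\nu'$ for $\ell\le2r_0$, and $V\le-\ell^{-1}$ for $\ell\ge r_0$.

Take a partition $\theta_1^2+\theta_2^2=1$ subordinate to these two regions, and apply \eqref{ims} with $w=C(r_0+\ell)^{-1}$. This gives $T_0-V\ge\theta_1(T_0-W-\nu)\theta_1$, and hence
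\[
\Tr(T_0-V)^-\ge\Tr(T_0-W-\nu)^- .
\]
If $\nu=0$, we put $\nu'=\tilde\nu=0$.

Since $\tilde\nu\ge\nu'$, Theorem~\ref{global} yields
\begin{align*}
\sum_j\la\Psi,(T_A-W)_{x_j}\Psi\ra&\ge\Tr(T_A-V)^-+\nu'N\\
&\ge\Tr(T_0-W-\nu)^-+\nu N-C_2\|\partial A\|^2-CR^{-\frac12}-CN\nu^2 .
\end{align*}
In these units the field energy is $(\alpha Z)^{-1}\|\partial A\|^2$. If $\kappa^*=(2C_2)^{-1}$, half of it absorbs $C_2\|\partial A\|^2$. Also $Z^2(R^{-1/2}+N\nu^2)\le C\cR$. Returning to atomic units and using \eqref{corr} and Theorem~\ref{A3}, we obtain
\[
\la\Psi,\mathsf H_{N,A}\Psi\ra+\frac1\alpha\|\nabla\times A\|^2\ge\mathcal E_N^\TF+\Scott+\frac1{2\alpha}\|\nabla\times A\|^2+\frac12\D_\Psi-C\cR .
\]
Both statements follow.
\end{proof}

\subsection{Related problems}

\begin{corollary}\label{const}
For all sufficiently small $\kappa>0$ the non-relativistic magnetic Scott function of \cite{EFS1} equals its non-magnetic value. In particular, it is not strictly decreasing. Likewise the function $S(\kappa,\gamma)$ of \cite{Ivr3} equals $S(\gamma)$ for all $\kappa\le\kappa^*$ in the range of Theorem 4.1 of that paper.
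\end{corollary}

\begin{proof}
Take $M=1$ and $N=Z\to\infty$, with $\alpha Z$ and $\beta Z$ fixed. Theorem 1.1 of \cite{EFS1} and Theorem 4.1 of \cite{Ivr3} identify these functions, in the units of those papers, with $\lim\frac12Z^{-2}(\E_N^*-\mathcal E_N^\TF)$. By Theorem~\ref{main} this limit is the same as without the field.
\end{proof}

\begin{remark}
(i) The remainder $O(Z^{5/3})$ cannot be improved in general. For a neutral atom with $\beta=0$, the Dirac and Schwinger terms \cite{FS} give $\E_N^*\le\E_N(0)\le\mathcal E_N^\TF+\Scott-cZ^{5/3}$.

(ii) We do not identify the coefficient of $Z^{5/3}$ for fixed $\alpha Z$. Theorem 4.3 of \cite{Ivr3} does this for subcritical $\beta Z$ when $\alpha Z$ decays slightly faster than $Z^{-1/9}$, and our result does not contain that theorem.

(iii) We do not claim that $\kappa^*$ is the stability threshold. Whether the Scott function stays constant up to that threshold remains open.
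\end{remark}

\appendix
\section{Appendix}

We state the known results used above. The first two inequalities are Theorem 2.3 of \cite{SSS} and Theorem 1.2 of \cite{BF1}, for the exponents that we need.

\begin{theorem}\label{A1}
\textup{(i)} $|p|-\frac2{\pi|x|}\ge c|p|^{2/3}-C$ on $L^2(\mathbb R^3)$.

\textup{(ii)} With a universal constant $C$,
\[
\Tr\Bigl(|D_A|-\frac2{\pi|x|}-U\Bigr)^-\ge-C\int\bigl(|\nabla\times A|^2+U_+^4\bigr)\,dx .
\]
\end{theorem}

The remaining two statements are in atomic units.

\begin{proposition}\label{A2}
Under assumption \eqref{as1}, $|\nu|\le CZ^{4/3}$, and $U=|x|^{-1}*\varrho^\TF$ satisfies $|\partial^jU|\le C\min(Z^{4/3},Z\ell^{-1})\ell^{-j}$ for $j\le3$.
\end{proposition}

\begin{proof}
Let $W^\TF=\sum_mZ_m|x-y_m|^{-1}-U$ and $\zeta^2=\min(Z\ell^{-1},\ell^{-4})$. We use the standard facts of Thomas-Fermi theory (\cite{LS} and Chapter 25 of \cite{Ivr1}):
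\[
W^\TF\ge0,\qquad-\Delta U=c(W^\TF+\nu)_+^{\frac32}\le C\zeta^3,\qquad|\nu|\le C\zeta^2\ \text{ on }\supp\varrho^\TF .
\]
Together with $N\asymp Z$ they give the bound on $\nu$ and the case $j=0$. If the ball of radius $\ell(x)/2$ around $x$ misses $\supp\varrho^\TF$, then $U$ is harmonic there and we are done. Otherwise $|W^\TF+\nu|\le C\zeta^2$ on this ball. Since $\ell^2\zeta\le1$, interior estimates bound the scaled $C^{1,1/2}$-norm of $W^\TF+\nu$ by $C\zeta^2$, and hence that of $\Delta U$ by $C\zeta^3$. Apply Schauder's estimate and $\ell^2\zeta^3\le\min(Z^{4/3},Z\ell^{-1})$.
\end{proof}

The last statement is the non-magnetic result of \cite{Ivr2}: Theorem 4.1(i) there, and Propositions 3.9 and 3.11 combined with the Thomas-Fermi equation. For $\beta=0$ the first inequality is in Chapter 25 of \cite{Ivr1}, and the second follows by letting $\beta\to0$.

\begin{theorem}\label{A3}
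Let \eqref{as1} hold, let $0\le\beta Z\le2\pi^{-1}$, and let $W$ be given by \eqref{W}. Then
\begin{gather*}
\E_N(0)\le\mathcal E_N^\TF+\Scott+C\cR,\\
\Tr\bigl(\tau_\beta(D_0)-W-\nu\bigr)^-+\nu N-\tfrac12\D(\varrho^\TF,\varrho^\TF)\ge\mathcal E_N^\TF+\Scott-C\cR .
\end{gather*}
\end{theorem}

\end{document}
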